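\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{remark}[Theorem]{Remark}

\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Fin}{F_{\mathrm{in}}}
\allowdisplaybreaks[4]

\begin{document}

\title[Euler limit of renormalized solutions of the rBE]{Hydrodynamic limit from renormalized solutions of the relativistic Boltzmann equation to the Euler equations with general initial data}
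\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the three-dimensional relativistic Euler equations from the DiPerna--Lions solutions of the relativistic Boltzmann equation for hard balls. The initial distribution only needs locally finite mass, energy and entropy. It may be large, rough and far from any Maxwellian. As the Knudsen number $\varepsilon$ tends to zero, the solutions converge in relative entropy, after an initial layer, in every backward light cone where the Euler flow issued from the five initial moments is Lipschitz and has positive density and temperature. For smoother flows and prepared data we obtain the optimal rate $\varepsilon$ and the Navier--Stokes--Fourier correction. The classical Euler equations follow when the light speed $\mathfrak{c}$ tends to infinity at a slow logarithmic rate.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
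\tableofcontents

\section{Introduction}

\subsection{The relativistic Boltzmann equation}
A gas of relativistic particles of unit rest mass is described by a density $F(t,x,p)\ge0$, with $x,p\in\R^3$, which solves
\begin{equation}\label{rb}
\cT F:=\partial_tF+\hat p\cdot\nabla_xF=\frac1\ep Q(F,F),\qquad F|_{t=0}=\Fin .
\end{equation}
Here $\ep\in(0,1]$ is the Knudsen number, $\fc\ge1$ is the light speed, and
\[
p^0=\sqrt{\fc^2+|p|^2},\qquad \hat p=\frac{\fc p}{p^0},\qquad w(p):=1+\fc(p^0-\fc).
\]
Thus $w-1$ is the kinetic energy. We write $F_*,F',F'_*$ for the values of $F$ at $q,p',q'$. As in \cite{WX}, we take the hard ball cross section, for which
\[
Q(F,G)=\int_{\R^3}\int_{\Sp}v_\phi\,(F'G'_*-FG_*)\,d\omega\,dq=:Q^+(F,G)-Q^-(F,G).
\]
The M{\o}ller velocity is $v_\phi=\fc g\sqrt s/(4p^0q^0)$, where $s=2(p^0q^0-p\cdot q+\fc^2)$ and $g=\sqrt{s-4\fc^2}$. With $\gamma_0=(p^0+q^0)/\sqrt s$, the outgoing momenta are $q'=p+q-p'$ and
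\begin{equation}\label{post}
\begin{aligned}
p'&=\frac{p+q}2+\frac g2\Big(\omega+(\gamma_0-1)\frac{(p+q)\cdot\omega}{|p+q|^2}(p+q)\Big),\\
p'^0&=\frac{p^0+q^0}2+\frac{g}{2\sqrt s}(p+q)\cdot\omega .
\end{aligned}
\end{equation}
The collision measure has two equivalent forms (see \cite{Groot,Strain}):
\begin{equation}\label{lambda}
d\lambda:=v_\phi\,d\omega\,dq\,dp=\frac{\fc s}2\,\delta^{(4)}(p^\alpha+q^\alpha-p'^\alpha-q'^\alpha)\frac{dp\,dq\,dp'\,dq'}{p^0q^0p'^0q'^0}.
\end{equation}
It is invariant under $p\leftrightarrow q$, under $p'\leftrightarrow q'$, and under $(p,q)\leftrightarrow(p',q')$. The collision invariants form the space $\cN=\operatorname{span}\{1,p_1,p_2,p_3,w\}$. The entropy dissipation is
\[
D(F)=\frac14\int(F'F'_*-FF_*)\log\frac{F'F'_*}{FF_*}\,d\lambda\in[0,\infty].
\]

\subsection{Renormalized solutions}
We consider all initial data satisfying
\begin{equation}\label{data}
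\Fin\ge0,\qquad\int_{B_R}\int_{\R^3}(w+|\log\Fin|)\Fin\,dp\,dx<\infty\quad\text{for every }R>0.
\end{equation}
For such data it is not known whether energy and momentum are conserved, since energy might escape to $|p|=\infty$. Following an idea of Lions--Masmoudi \cite{LM}, we record this loss by a measure. For a function $\psi(t,x,p)$ put
\[
\psi^\infty(t,x,\sigma)=\lim_{r\to\infty}\frac{\psi(t,x,r\sigma)}{w(r\sigma)},\qquad\sigma\in\Sp .
\]
A \emph{causal weight} is a function $0\le\zeta\in C^1_c([0,\infty)\times\R^3)$ with $\partial_t\zeta+\fc|\nabla_x\zeta|\le0$. It satisfies $\cT\zeta\le0$ for every $p$.

\begin{Definition}\label{def}
Let $F\ge0$. Suppose that, for every $R$, the function $F$ is continuous in $t\ge0$ and $(w+|\log F|)F$ is locally bounded in $t\ge0$, both with values in $L^1(B_R\times\R^3)$. We call $F$ an \emph{admissible solution} of \eqref{rb} if the following hold.

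(A1) For a.e.\ $(x,p)$, the functions $Q^\pm(F,F)(t,x+t\hat p,p)$ are locally integrable in $t$, and \eqref{rb} holds in integrated form along this characteristic.

(A2) There are nonnegative Radon measures $m_t$ on $\R^3\times\Sp$, measurable and locally bounded in $t$, with the following property. For each $\psi=\psi_0+\psi_1\cdot p+\psi_2w$ with coefficients in $C^1_c([0,\infty)\times\R^3)$, and for a.e.\ $t$,
\[
\iint\psi F(t)+\int\psi^\infty dm_t=\iint\psi(0)\Fin+\int_0^t\Big(\iint(\cT\psi)F+\int(\cT\psi)^\infty dm_{t'}\Big)dt'.
\]

(A3) For each causal weight $\zeta$ and a.e.\ $t$,
\[
\iint\zeta F\log F(t)+\frac1\ep\int_0^t\!\!\int\zeta D(F)\le\iint\zeta(0)\Fin\log\Fin+\int_0^t\!\!\iint(\cT\zeta)F\log F .
\]
\end{Definition}

Condition (A1) is the mild form of \eqref{rb}, which is equivalent to the renormalized form \cite{DL,Jiang}. Classical solutions with rapid decay in $p$ are admissible with $m_t=0$. We check in the appendix that the usual DiPerna--Lions construction also yields (A2) and (A3).

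\begin{Proposition}\label{exist}
For all $\ep,\fc$ and every $\Fin$ satisfying \eqref{data}, equation \eqref{rb} has a global admissible solution.
\end{Proposition}

\subsection{The relativistic and the classical Euler equations}
A fluid state $U=(n,u,\theta)$ consists of a proper density $n>0$, the spatial part $u\in\R^3$ of a four-velocity, and a temperature $\theta>0$. With $u^0=\sqrt{\fc^2+|u|^2}$, its Maxwellian is
\begin{equation}\label{maxw}
M=M_U(p)=\frac{n}{Z(\theta)}\exp\Big(\frac{\fc^2+u\cdot p-u^0p^0}{\theta}\Big),\qquad Z(\theta)=\int_{\R^3}e^{-(w-1)/\theta}dp .
\end{equation}
The relativistic Euler equations for $U(t,x)$ are
\begin{equation}\label{re}
\int_{\R^3}\psi\,\cT M\,dp=0\qquad\text{for all }\psi\in\cN .
\end{equation}
With $x^0=\fc t$ and $g^{\alpha\beta}=\operatorname{diag}(-1,1,1,1)$, they read (see \cite{SS})
\[
\partial_\alpha(nu^\alpha)=0,\qquad\partial_\alpha\Big(n\frac{K_3(\fc^2/\theta)}{K_2(\fc^2/\theta)}u^\alpha u^\beta+n\theta g^{\alpha\beta}\Big)=0,
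\]
where $K_j$ are modified Bessel functions. When $\fc=\infty$ we have $\hat p=p$ and $w=1+|p|^2/2$, and $M_U$ becomes
\[
\mu_U=\frac{n}{(2\pi\theta)^{3/2}}e^{-|p-u|^2/(2\theta)}.
\]
Then \eqref{re} is the classical compressible Euler system of a monatomic gas.

We work in truncated backward light cones. For $R>\fc T>0$ let
\[
\Omega_t=\{|x|<R-\fc t\},\qquad\cC=\{(t,x):0\le t\le T,\ x\in\Omega_t\}.
\]
Throughout, $K$ is a fixed compact convex subset of $(0,\infty)\times\R^3\times(0,\infty)$, and $U:\cC\to K$ is a Lipschitz solution of \eqref{re}. We measure the distance from $F$ to $M=M_{U(t,x)}$ by the relative entropy:
\begin{gather*}
h(F|M)=F\log\frac FM-F+M\ge0,\qquad H(F|M)=\int_{\R^3}h(F|M)\,dp,\\
\cH(t)=\int_{\Omega_t}H(F|M)\,dx,\qquad\cD(t)=\int_{\Omega_t}D(F)\,dx .
\end{gather*}

\subsection{A brief history of the Euler limit}
The derivation of gas dynamics from kinetic theory is part of Hilbert's sixth problem. For the Newtonian Boltzmann equation, the limit to smooth Euler flows goes back to Nishida \cite{Nishida} and Caflisch \cite{Caflisch}. See \cite{UA,Lach} for initial layers, \cite{GJJ} for an $L^2$--$L^\infty$ proof, and \cite{Yu,HWWY,CKK} for one-dimensional flows with shocks. In the relativistic case, Speck--Strain \cite{SS} justified the Hilbert expansion, and Wang--Xiao \cite{WX} made it uniform in $\fc$ and reached the classical Euler equations. Charged gases are treated in \cite{GX,WXZ} and the incompressible limit in \cite{LZ}. All these works construct strong solutions by perturbing a Maxwellian or an approximate solution.

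Bardos--Golse--Levermore \cite{BGL} proposed to derive fluid equations from the global solutions of DiPerna--Lions \cite{DL}, using only the physical bounds. This program has succeeded when the gas is close in entropy to a constant Maxwellian. It gives the incompressible Navier--Stokes \cite{GSR}, incompressible Euler \cite{BGP,LM,SR1,SR2} and acoustic \cite{JLM} limits. The compressible Euler limit has resisted, because the local conservation laws are unknown and the entropy does not control the energy flux; see \cite[Chapter 6]{SR3}. The natural tool is the relative entropy method of Dafermos \cite{Daf} and Yau \cite{Yau}. It applies to BGK models of isentropic gas dynamics \cite{BV}, and to the full BGK model under a priori bounds on higher moments and on the macroscopic fields \cite{Alves}. For particle systems with noise, Olla--Varadhan--Yau \cite{OVY} controlled the energy flux by choosing a kinetic energy with bounded gradient. We borrow their observation, since the relativistic kinetic energy has this property.

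Renormalized solutions of \eqref{rb} were constructed by Dudy\'nski--Ekiel-Je\.zewska \cite{DE} and Jiang \cite{Jiang}, and their long-time behavior was studied by Andr\'easson \cite{And}. We know of no earlier Euler limit for these solutions.

\subsection{Main results}
The first theorem gives the Euler limit for general data.

\begin{Theorem}\label{thm1}
Fix $\fc\ge1$. Let $\Fin$ satisfy \eqref{data}, and let $U:\cC\to K$ be a Lipschitz solution of \eqref{re} with the same initial moments:
\begin{equation}\label{match}
\int_{\R^3}(1,p,p^0)\,\big(\Fin(x,p)-M(0,x,p)\big)\,dp=0\qquad\text{for a.e. }x\in\Omega_0 .
\end{equation}
For each $\ep$, let $F^\ep$ be any admissible solution of \eqref{rb}. Then, for any times $t_\ep\le T$ with $t_\ep/\ep\to\infty$,
\begin{equation}\label{conv}
\lim_{\ep\to0}\ \sup_{t_\ep\le t\le T}\int_{\Omega_t}\int_{\R^3}\Big(h(F^\ep|M)+w|F^\ep-M|\Big)\,dp\,dx=0 .
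\end{equation}
The same holds if $F^\ep$ starts from data $\Fin^\ep$ such that $\Fin^\ep\to\Fin$ in $L^1(\Omega_0\times\R^3)$ and $\int_{\Omega_0}H(\Fin^\ep|M(0))\,dx\to\int_{\Omega_0}H(\Fin|M(0))\,dx$.
\end{Theorem}

\begin{remark}
Only five moments of $\Fin$ have to be regular. The function $\Fin$ itself may be unbounded, may vanish on large sets, and need not have any moment beyond the energy. The initial relative entropy is in general of order one, and the Euler flow may have any amplitude.
\end{remark}

\begin{remark}
The theorem is local, and the cone may be centered anywhere. It therefore covers periodic flows and flows in $\R^3$ during their whole Lipschitz lifespan. Outside $\cC$ there may be shocks or vacuum. In particular, after the first singularity the limit still holds wherever the past light cone contains no singularity. We do not treat shocks inside the cone.
\end{remark}

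The second theorem is quantitative. Let $\bL f=-M^{-1}[Q(Mf,M)+Q(M,Mf)]$, and let $\bP$ be the orthogonal projection of $L^2(M\,dp)$ onto $\cN$. By \eqref{re}, the function $\Psi:=\cT\log M$ is orthogonal to $\cN$. The first Chapman--Enskog term and the non-fluid part of $F$ are
\begin{equation}\label{CE}
\phi:=-\bL^{-1}\Psi\in\cN^\perp,\qquad F^\perp:=F-M\,\bP(F/M).
\end{equation}
Note that $\bP(F/M)$ depends only on the five moments of $F$. We write $\nabla=\nabla_{t,x}$.

\begin{Theorem}\label{thm2}
Let $F$ be an admissible solution of \eqref{rb}, and let $U:\cC\to K$ be a solution of \eqref{re} with $|\nabla U|\le\Lambda$. Condition \eqref{match} is not required.

\emph{(i)} There is a constant $C$, depending only on $K$, such that for $0\le t\le T$,
\begin{equation}\label{est1}
\cH(t)+\frac1{2\ep}\int_0^t\cD\,dt'\le e^{C\Lambda\fc t}\Big(\cH(0)+C\ep\|\nabla U\|_{L^2(\cC)}^2\Big).
\end{equation}

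\emph{(ii)} Suppose also that $|\nabla^2U|\le\Lambda$. There are $C$ and $\ep_0>0$, depending only on $K$ and $\Lambda$, such that for $\ep\le\ep_0$,
\begin{equation}\label{est2}
\sup_{0\le t\le T}\cH(t)\le Ce^{C\fc T}\big(\cH(0)+\ep^2R^3\big).
\end{equation}

\emph{(iii)} In the setting of \emph{(ii)}, put $\delta=\cH(0)+\ep^2$. Then
\begin{equation}\label{est3}
\int_{\cC}\int_{\R^3}w\,|F^\perp-\ep M\phi|\,dp\,dx\,dt\le C'\big(\delta+\sqrt{\ep\delta}\big),
\end{equation}
where $C'$ depends only on $K,\Lambda,\fc,R,T$.
\end{Theorem}

\begin{remark}
If $\cH(0)=o(\ep)$, then \eqref{est3} gives $F^\perp/\ep\to M\phi$ strongly. The fluxes of $M\phi$ are the viscous stress and the heat conduction term of the Chapman--Enskog theory. So the relativistic laws of Navier--Stokes and Fourier hold for renormalized solutions up to $o(\ep)$. If $\cH(0)=O(\ep^2)$, then \eqref{est2} and \eqref{cl3} below give $\|w(F-M)\|_{L^1}=O(\ep)$. By \eqref{est3} this rate is optimal unless $\Psi\equiv0$.
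\end{remark}

Since the dependence on $\fc$ is explicit, we can also take the Newtonian limit.

\begin{Theorem}\label{thm3}
Let $U^\infty$ solve the classical Euler equations on $[0,T]\times\R^3$. For large $\fc$, let $U^\fc:[0,T]\times\R^3\to K$ solve \eqref{re}, with
\begin{equation}\label{family}
|\nabla U^\fc|+|\nabla^2U^\fc|+\fc^2|U^\fc-U^\infty|\le\Lambda .
\end{equation}
Fix $R_0>0$. Let $F^{\ep,\fc}$ be admissible solutions whose initial relative entropy $\cH(0)$, taken with respect to $M_{U^\fc(0)}$ on $B_{R_0+\fc T}$, is at most $1$. Then for $\ep\le\ep_0$,
\begin{equation}\label{est4}
\sup_{0\le t\le T}\|F^{\ep,\fc}(t)-\mu_{U^\infty(t)}\|_{L^1(B_{R_0}\times\R^3)}\le Ce^{C\fc}\big(\ep+\sqrt{\cH(0)}\big)+C\fc^{-2},
\end{equation}
with $C$ and $\ep_0$ independent of $\ep$ and $\fc$.
\end{Theorem}

\begin{remark}
Families satisfying \eqref{family} are provided by \cite[Section 3]{WX} for data in a high Sobolev space. The right side of \eqref{est4} tends to zero if $\fc\to\infty$ and $\fc\le\kappa\log\frac1{\ep+\cH(0)}$ with $\kappa$ small. The smooth solutions of \cite{WX} need no relation between $\ep$ and $\fc$. We have not removed this relation for renormalized solutions, and we make no claim about the Newtonian Boltzmann equation itself.
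\end{remark}

\subsection{Main difficulties and strategy of the proof}
Formally,
\[
\frac{d\cH}{dt}+\frac1\ep\cD\le-\int_{\Omega_t}\int_{\R^3}\Psi(F-M)\,dp\,dx .
\]
There are four obstacles to using this inequality.

The first is the defect in the conservation laws. The escaped energy behaves like a gas of massless particles. It contributes positively to the relative entropy, and its flux is at most $\fc$ times its density. It can therefore be included in Gr\"onwall's inequality.

The second is the right side. We must bound it without any information on the density or temperature of $F$. Lemma \ref{closure} gives, for every $F$,
\[
\Big|\int\Psi(F-M)\,dp\Big|\le C|\nabla U|\big(\fc H(F|M)+\sqrt{D(F)}\big).
\]
Its proof uses the fluctuation $\sqrt{F/M}-1$, as in \cite{GSR}. Where $\log(F/M)$ exceeds a small multiple of $w$, the entropy controls the energy, and $|\hat p|\le\fc$ controls the flux. Elsewhere the spectral gap of $\bL$ applies.

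The third is that $\cH(0)$ is not small for general data. We show that the dissipation removes all of it in a time of order $\ep$. An $L^1$ estimate of the type found by Lions \cite{Lions} shows that $F^\ep(\ep\tau)$ converges to the solution $G(\tau)$ of the spatially homogeneous equation. This convergence alone gives no upper bound on the entropy of $F^\ep$, but it gives a lower bound on the dissipation. It remains to prove that $\int_0^\infty D(G)\,d\tau$ equals the initial relative entropy exactly, assuming only finite energy and entropy. This is Proposition \ref{homog}.

The fourth concerns the optimal rate. The natural reference state $M(1+\ep\phi)$ cannot be inserted into the relative entropy, because $\int\phi\,Q(F,F)\,dp$ need not be integrable in $(t,x)$. We subtract from $h(F|M)$ a corrector that is bounded in $F/M$. The leading terms then form an exact square.

\subsection{Organization of the paper}
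Section \ref{sec2} collects facts on collisions and Maxwellians. Section \ref{sec3} contains the estimates on the collision operators. Theorem \ref{thm2}(i) is proved in Section \ref{sec4} and Theorem \ref{thm1} in Section \ref{sec5}. Section \ref{sec6} completes the proofs of Theorems \ref{thm2} and \ref{thm3}. The appendix proves Proposition \ref{exist}.

\subsection{Notations}
Unless stated otherwise, the positive constants $C$ and $\kappa$ depend only on $K$, and $A\lesssim B$ means $A\le CB$. We put
\[
\nu=1+|\hat p|,\qquad\Delta f=f'+f'_*-f-f_*,\qquad d\lambda_M=MM_*\,d\lambda .
\]
The measure $\lambda_M$ has the same symmetries as $\lambda$. The inner product and norm of $L^2(M\,dp)$ are $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$. We set $\|f\|_\nu=\|\sqrt\nu f\|$ and write $\|\cdot\|_\lambda$ for the norm of $L^2(d\lambda_M)$. The symbol $\iint$ without differentials denotes integration in $(x,p)$.

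\section{Preliminaries}\label{sec2}

The identity $|p|^2=2(w-1)+(w-1)^2/\fc^2$ gives
\begin{equation}\label{w}
\max\{1,|p|\}\le w\le1+\tfrac12|p|^2,\qquad\nu\le2\min\{\fc,w\}.
\end{equation}
We have $4v_\phi^2=|\hat p-\hat q|^2-\fc^{-2}|(\hat p-\hat q)\times\hat q|^2$. Hence
\begin{equation}\label{vphi}
\frac{\fc}{2q^0}|\hat p-\hat q|\le v_\phi\le\frac12|\hat p-\hat q|\le\min\{\fc,\ \nu+\nu_*,\ \nu\nu_*\}.
\end{equation}
By \eqref{maxw},
\begin{equation}\label{logM}
\log M=\log\frac n{Z(\theta)}-\frac{w(u)-1}\theta+\frac{u\cdot p}\theta-\frac{u^0}{\fc\theta}(w-1).
\end{equation}
The coefficients of $1,p,w$ are smooth in $U\in K$, uniformly in $\fc\ge1$. Moreover $|p|\le\sqrt{2w}+w/\fc$ and $(u^0-|u|)/\fc\ge(1+2|u|)^{-1}$. So there is $\eta=\eta(K)>0$, fixed from now on, such that
\begin{equation}\label{Mbd}
e^{-Cw}\lesssim M\lesssim e^{-2\eta w},\qquad|\Psi|\lesssim|\nabla U|\,\nu w .
\end{equation}
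Pairing $q$ with $-q$ in the lower bound of \eqref{vphi}, we find
\begin{equation}\label{nu}
\int_{|q|\le1}v_\phi\,dq\ge\kappa\nu,\qquad\nu\lesssim\nu_M:=4\pi\int v_\phi M_*\,dq\lesssim\nu .
\end{equation}

The functions $w,\hat p,v_\phi,p',q',M$ depend continuously on $(\fc,U)$ in the compact set $[1,\infty]\times K$, locally uniformly in the momenta. The value $\fc=\infty$ corresponds to Newtonian hard spheres. In particular, the Gram matrix of $1,p,w$ in $L^2(M\,dp)$ is uniformly invertible, and
\begin{equation}\label{P}
|\bP f|\lesssim w\int w|f|M\,dp\lesssim w\|f\| .
\end{equation}

The next lemma contains a Povzner inequality and a Carleman representation. See \cite{LR,SY,JSY} for related relativistic formulas.

\begin{Lemma}\label{geom}
For all $p,q$,
\begin{equation}\label{povz}
\frac1{4\pi}\int_{\Sp}\big((w')^2+(w'_*)^2\big)\,d\omega\le\frac23(w+w_*)^2 .
\end{equation}
For $L\ge1$ and $f\ge0$, with $C_L$ independent of $p$ and $\fc$,
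\begin{equation}\label{carl}
\int_{|q|\le L}\int_{\Sp}v_\phi\,(f'+f'_*)\,d\omega\,dq\le C_L\int_{\R^3}\frac{f(p')}{|p-p'|}\,dp' .
\end{equation}
\end{Lemma}

\begin{proof}
Put $S=w+w_*$. By \eqref{post}, when $\omega$ is uniform on $\Sp$, each of $w'$ and $w'_*$ is uniform on a subinterval of $[0,S]$ with center $S/2$. Its second moment is at most $S^2/4+S^2/12$. This proves \eqref{povz}.

Next let $k=p-p'$ and $k^0=p^0-p'^0$, so that $|k^0|\le|k|$. Integrating out $q'$ in \eqref{lambda} gives
\begin{equation}\label{kernel}
\begin{gathered}
\int_{\R^3}\int_{\Sp}v_\phi\,a(q)f'\,d\omega\,dq=\int_{\R^3}N[a](p,p')f(p')\,dp',\\
N[a](p,p')=\int_{\R^3}\frac{\fc s\,a(q)}{2p^0p'^0q^0}\,\delta\Big(k\cdot q-k^0q^0+\frac{|k|^2-(k^0)^2}2\Big)dq .
\end{gathered}
\end{equation}
Since $s\le4p^0q^0$, the prefactor is at most $2|a|$. For $|q|\le L$, the derivative in $q$ of the argument of $\delta$ in the direction $k/|k|$ is at least $|k|(1-|q|/q^0)\ge\kappa_L|k|$. Integrating first in this direction gives $N[\one_{|q|\le L}]\le C_L/|k|$. The change $\omega\to-\omega$ exchanges $f'$ and $f'_*$, and \eqref{carl} follows.
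\end{proof}

Observe that $k^0q^0=(w-w')q^0/\fc$. So the argument of $\delta$ in \eqref{kernel} converges in $C^1_{\rm loc}(dq)$ as $\fc\to\infty$, and the prefactor converges too. Consequently, for $p\ne p'$, the value $N[a](p,p')$ is continuous in $\fc\in[1,\infty]$ and in $a\in C_c(B_L)$.

The following facts are classical \cite{CK,And,CIP}. We recall how they reduce to the textbook case of smooth collision invariants \cite{Groot,CIP}.

\begin{Lemma}\label{inv}
\emph{(i)} Let $1\le\fc\le\infty$. If $f$ is real valued and measurable, and $\Delta f=0$ $\lambda$-a.e., then $f\in\cN$.

\emph{(ii)} Let $\fc<\infty$. If $0\le G\in L^1$, $G\not\equiv0$ and $D(G)=0$, then $G$ is a Maxwellian.
\end{Lemma}

\begin{proof}
(i) By \eqref{nu} and \eqref{carl}, for a.e.\ $p$ in a given ball we can choose $(q,\omega)$ with $\Delta f=0$ and with $f_*,f',f'_*$ bounded independently of $p$. So $f$ is locally bounded. Now average $f=f'+f'_*-f_*$ against a smooth cutoff supported near a collision with $p\notin\{q,p',q'\}$. The resulting kernels are smooth by \eqref{kernel}. Hence $f$ is smooth, and $f\in\cN$.

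(ii) The product $\one_{G>0}(p)\one_{G>0}(q)$ is a.e.\ a function of $p^\alpha+q^\alpha$, and $(p,q)\mapsto p^\alpha+q^\alpha$ is a submersion for $p\ne q$. So if the set $X$ of density points of $\{G>0\}$ contains two points $p\ne q$, it contains all the corresponding $p'$. In a suitable Lorentz frame, $X$ therefore contains a sphere $\{w-1=E\}$ with $E>0$. Collisions between points of this sphere produce every momentum with $w-1\le2E$. By iteration $X=\R^3$, and (i) applies to $\log G$.
\end{proof}

\section{Uniform-in-$\fc$ estimates on the collision operators}\label{sec3}

\subsection{Estimates on $\bL$ and $\bL^{-1}$}
We have
\[
\bL f=-\int_{\R^3}\int_{\Sp}v_\phi M_*\,\Delta f\,d\omega\,dq,\qquad\langle\bL f_1,f_2\rangle=\frac14\int\Delta f_1\,\Delta f_2\,d\lambda_M .
\]
Fix a continuous function $\chi_0:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The cutoff
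\begin{equation}\label{chi}
\chi=\chi_0\big((w+w_*)/L\big)
\end{equation}
is unchanged by collisions. In the spirit of \cite{GMM}, we split
\begin{equation}\label{split}
\bL f=\nu_M(f-\bK f)-\bS f,
\end{equation}
where
\[
\bK f=\frac2{\nu_M}\int\!\!\int v_\phi M_*(1-\chi)f'\,d\omega\,dq,\qquad\bS f=\int\!\!\int v_\phi M_*(2\chi f'-f_*)\,d\omega\,dq .
\]

\begin{Lemma}\label{KS}
For $L=L(K)$ large, $\bK w^2\le\frac34w^2$, and $\bK$ has norm at most $\frac34$ on $L^2(\nu_MM\,dp)$. Moreover $|\bS f|\lesssim\nu\|f\|$. The operator $M^{1/2}\bS M^{-1/2}$ on $L^2(dp)$ is Hilbert--Schmidt, and it is continuous in that norm with respect to $(\fc,U)\in[1,\infty]\times K$.
\end{Lemma}

\begin{proof}
By \eqref{povz}, the region $w_*\le w/20$ contributes at most $\frac23(\frac{21}{20})^2w^2<0.74\,w^2$ to $\bK w^2$. On the rest of the support of $1-\chi$ we have $L\le w+w_*\le21w_*$. By \eqref{vphi} and \eqref{nu}, this part contributes at most $C\int_{w\ge L/21}\nu w^2M\,dp$, which is below $0.01$ for large $L$. So $\bK w^2\le\frac34w^2$. The operator $\bK$ preserves positivity and is symmetric on $L^2(\nu_MM\,dp)$. Schur's test with the function $w^2$ gives the norm bound.

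By \eqref{carl} and \eqref{Mbd}, the kernel of $M^{1/2}\bS M^{-1/2}$ is bounded by
\[
C|p-p'|^{-1}\one_{w,w'\le2L}+C\nu\nu'\sqrt{MM'}.
\]
This gives $|\bS f|\lesssim\nu\|f\|$. It also gives a majorant in $L^2(dp\,dp')$ independent of $(\fc,U)$. The kernel is continuous in $(\fc,U)$ for $p\ne p'$, by the observation after Lemma \ref{geom}. Dominated convergence completes the proof.
\end{proof}

The coercivity estimate below is known for fixed $\fc$ \cite{GS} and for large $\fc$ \cite[Proposition 4.13]{WX}. We use the contradiction argument of \cite{WX}, which the splitting \eqref{split} makes short.

\begin{Proposition}\label{gap}
Uniformly for $1\le\fc<\infty$ and $U\in K$,
\begin{equation}\label{coer}
\|f\|_\nu\lesssim\|\Delta f\|_\lambda\qquad\text{for all }f\in\cN^\perp .
\end{equation}
Moreover, if $\psi\in\cN^\perp$ and $|\psi|\le\nu w^2$, then $|\bL^{-1}\psi|\lesssim w^2$.
\end{Proposition}

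\begin{proof}
Suppose \eqref{coer} fails. Then there are parameters $(\fc_j,U_j)\to(\fc,U)\in[1,\infty]\times K$ and functions $f_j\in\cN_j^\perp$ such that
\[
\int\nu_{M_j}M_jf_j^2\,dp=1,\qquad\langle\bL_jf_j,f_j\rangle\to0 .
\]
Along a subsequence, $\sqrt{M_j}f_j\rightharpoonup\sqrt Mf$ in $L^2(dp)$, with $f\in\cN^\perp$ and $\|f\|_\nu<\infty$. Lemma \ref{KS} gives $\langle\bL_jf_j,f_j\rangle\ge\frac14-\langle\bS_jf_j,f_j\rangle$. In the limit $\langle\bS f,f\rangle\ge\frac14$, so $f\ne0$.

Let $a\in C_c(\R^3)$. The Cauchy--Schwarz inequality for the form of $\bL_j$ gives $\langle f_j,\bL_ja\rangle\to0$. By dominated convergence, $\sqrt{M_j}\bL_ja\to\sqrt M\bL a$ in $L^2(dp)$. Hence $\int\Delta f\,\Delta a\,d\lambda_M=0$, and by density $\Delta f=0$. Lemma \ref{inv} gives $f\in\cN$, a contradiction.

For finite $\fc$ the operator $\bL$ is bounded and self-adjoint. By \eqref{coer} it is invertible on $\cN^\perp$, and $f=\bL^{-1}\psi$ satisfies $\|f\|\lesssim1$. By \eqref{split},
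\[
f=\sum_{j\ge0}\bK^j\Big(\frac{\psi+\bS f}{\nu_M}\Big)\qquad\text{in }L^2(\nu_MM\,dp).
\]
By Lemma \ref{KS}, the $j$-th term is bounded pointwise by $C(3/4)^jw^2$.
\end{proof}

\subsection{A nonlinear closure estimate}
Let $F=F(p)\ge0$ with $H:=H(F|M)<\infty$. Put
\begin{equation}\label{fxi}
z=\frac FM,\qquad f=\sqrt z-1,\qquad\xi=\sqrt{z'z'_*}-\sqrt{zz_*}=\Delta f+f'f'_*-ff_* .
\end{equation}
We have $z\log z-z+1\ge(\sqrt z-1)^2$ and $(a-b)\log\frac ab\ge4(\sqrt a-\sqrt b)^2$. Therefore
\begin{equation}\label{basic}
\|f\|^2\le H,\qquad\|\xi\|_\lambda^2\le D(F).
\end{equation}

\begin{Lemma}\label{closure}
Let $\varphi\in\cN^\perp$ satisfy $|\varphi|\le aw^2$ for a number $a\ge0$. Put
\[
D_\varphi=\|\xi-\Delta\varphi\|_\lambda^2,\qquad r=f-\bP f-\varphi .
\]
Then
\begin{align}
\|r\|&\lesssim H+a\sqrt H+\sqrt{D_\varphi},\label{cl1}\\
\int\nu wf^2M\,dp&\lesssim\fc H+a\sqrt H+\min\{1,H^{1/4}\}\sqrt{D_\varphi},\label{cl2}\\
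\int w|F-M|\,dp&\lesssim H+\sqrt H .\label{cl3}
\end{align}
\end{Lemma}

\begin{proof}
By \eqref{vphi}, $\|f'f'_*\|_\lambda=\|ff_*\|_\lambda\lesssim\|f\|\|f\|_\nu$. This is finite because $\nu\le2\fc$. Since $r\in\cN^\perp$ and $\Delta r=(\xi-\Delta\varphi)-f'f'_*+ff_*$, estimates \eqref{coer} and \eqref{P} give
\[
\|r\|_\nu\le C\sqrt{D_\varphi}+C\|f\|\big(\|f\|+a+\|r\|_\nu\big).
\]
If $C\|f\|\le\frac12$, we absorb the last term and obtain \eqref{cl1}. Otherwise $\|f\|$ is bounded below, and
\[
\|r\|\le\|f\|+\|\varphi\|\lesssim\|f\|^2+a\|f\| .
\]
So \eqref{cl1} holds in both cases.

Let $\mathcal B=\{p:\log z>1+\eta w\}$. On $\mathcal B$ we have $h(F|M)\ge\eta wF$ and $f^2M\le F$. Hence
\begin{equation}\label{large}
\int_{\mathcal B}wf^2M\,dp\lesssim H,\qquad\int_{\mathcal B}\nu wf^2M\,dp\lesssim\fc H .
\end{equation}
The function $\bar f=f\one_{\mathcal B^c}$ satisfies $\bar f^2\le e^{1+\eta w}$, so $\|w^4\bar f\|\lesssim1$ by \eqref{Mbd}. It follows that
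\[
\|w^2\bar f\|^2\le\|\bar f\|\,\|w^4\bar f\|\lesssim\min\{1,\sqrt H\}.
\]
Write $\bar f^2=\bar f(\bP f+\varphi+r)$. Then
\[
\int w^2\bar f^2M\,dp\lesssim\|f\|(\|f\|+a)+\min\{1,H^{1/4}\}\|r\| .
\]
Together with $\nu\le2w$, \eqref{cl1} and \eqref{large}, this proves \eqref{cl2}. Finally, $F-M=(2f+f^2)M$ and $\int w\bar f^2M\,dp\le\|w\bar f\|\|f\|\lesssim\sqrt H$. With \eqref{large} this gives \eqref{cl3}.
\end{proof}

\section{Relative entropy estimates in light cones}\label{sec4}

Let $\chi_1$ be a smooth nondecreasing function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. The causal weights
\begin{equation}\label{zeta}
\zeta_j(t,x)=\chi_1\Big(j(R-\fc t)-\sqrt{1+j^2|x|^2}\Big)
\end{equation}
are supported in $\{|x|<R-\fc t\}$ and converge pointwise to the indicator of this set.

\begin{Lemma}\label{REI}
Let $F$ be admissible and $|\nabla U|\le\Lambda$. Write $h=h(F|M)$. For $\zeta=\zeta_j$ and a.e.\ $t\in(0,T)$,
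\begin{multline}\label{rei}
\iint\zeta h(t)+2\eta\int\zeta\,dm_t\le\iint\zeta h(0)+\int_0^t\!\!\iint(\cT\zeta)h+C\Lambda\fc\int_0^t\!\!\int\zeta\,dm_{t'}\,dt'\\
-\int_0^t\!\!\int\zeta\Big(\frac1\ep D(F)+\int\Psi(F-M)\,dp\Big)dx\,dt' .
\end{multline}
\end{Lemma}

\begin{proof}
Let $\ell$ be a mollification of $\log M$ in $(t,x)$, taken forward in time. For a small mollification parameter it is defined on the support of $\zeta$ up to any given time less than $T$. It is a combination of $1,p,w$ with smooth coefficients. By \eqref{Mbd} and \eqref{w},
\[
-\ell^\infty\ge2\eta,\qquad|\cT\ell|\le C\Lambda\fc\,w .
\]
Apply (A2) to $\psi=-\zeta(\ell+1)$. Then $\psi^\infty\ge2\eta\zeta$. Since $\zeta$ is causal,
\[
(\cT\psi)^\infty=(\partial_t\zeta+\fc\,\sigma\cdot\nabla_x\zeta)(-\ell^\infty)-\zeta(\cT\ell)^\infty\le C\Lambda\fc\,\zeta .
\]
We insert these two bounds in the terms containing $m$. We then remove the mollification in the terms containing $F$, by dominated convergence. Finally we add (A3) and the identity
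\[
\iint\zeta M(t)=\iint\zeta M(0)+\int_0^t\!\!\iint(\cT\zeta+\zeta\Psi)M .
\]
Since $h=F\log F-F(\log M+1)+M$, the sum is \eqref{rei}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm2}(i)}]
The Euler equations give $\Psi\in\cN^\perp$ for a.e.\ $(t,x)$. So, in the notation \eqref{fxi},
\[
\int\Psi(F-M)\,dp=2\langle\Psi,f-\bP f\rangle+\int\Psi f^2M\,dp .
\]
By \eqref{Mbd}, \eqref{basic} and Lemma \ref{closure} with $\varphi=0$,
\[
\Big|\int\Psi(F-M)\,dp\Big|\lesssim|\nabla U|\big(\fc H(F|M)+\sqrt{D(F)}\big).
\]
Condition (A3), with a weight that is positive on $\overline\cC$, shows that $D(F)\in L^1(\cC)$. In \eqref{rei} we drop the term $(\cT\zeta)h\le0$ and let $j\to\infty$. The bounded function $\cE(t)=\cH(t)+2\eta\,m_t(\Omega_t\times\Sp)$ then satisfies, for a.e.\ $t$,
\begin{equation}\label{key}
\cE(t)+\frac1\ep\int_0^t\cD\le\cH(0)+C\Lambda\fc\int_0^t\cE+C\|\nabla U\|_{L^2(\cC)}\Big(\int_0^t\cD\Big)^{1/2}.
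\end{equation}
The inequalities of Young and Gr\"onwall give \eqref{est1} for a.e.\ $t$. Since $F$ is continuous in time with values in $L^1$, Fatou's lemma shows that $\cH$ is lower semicontinuous. So \eqref{est1} holds for every $t$.
\end{proof}

\section{The initial layer and the hydrodynamic limit for general data}\label{sec5}

In this section $\fc$ is fixed, and constants may depend on $\fc$ and on the data.

\subsection{An $L^1$ comparison estimate}

\begin{Lemma}\label{L1}
Let $F$ be admissible. Let $G\ge0$ be continuous in $t$ with values in $L^1(B_R\times\R^3)$, and let $\int G\,dp\le\bar\rho$. Suppose that $\ep\cT G=Q(G,G)+\mathcal R$ in the sense of distributions, with $\mathcal R$ integrable. Then for $0\le t\le T$,
\[
\|(F-G)(t)\|_{L^1(\Omega_t\times\R^3)}\le e^{C\bar\rho t/\ep}\Big(\|\Fin-G(0)\|_{L^1(\Omega_0\times\R^3)}+\frac3\ep\int_0^t\|\mathcal R\|_{L^1(\Omega_0\times\R^3)}\,dt'\Big).
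\]
\end{Lemma}

\begin{proof}
Let $J=\min\{F,G\}$. Both $F$ and $G$ are absolutely continuous along almost every characteristic. We have $Q^+(F,F)\ge Q^+(J,J)$. On the set $\{G>F\}$ we also have $Q^-(F,F)-Q^-(G,G)\le Q^-(G,(F-G)_+)$. Therefore
\[
\ep\cT(G-F)_+\le\big[Q^+(G,G)-Q^+(J,J)\big]+Q^-\big(G,(F-G)_+\big)+|\mathcal R| .
\]
The right side is nonnegative. Since $v_\phi\le\fc$, its integral in $p$ is at most $8\pi\fc\bar\rho\int|F-G|\,dp+\int|\mathcal R|\,dp$.

Now write $|F-G|=2(G-F)_++F-G$. Use (A2) with $\psi=\zeta_j$, for which the terms with $m$ vanish, and the mass balance for $G$. For $\zeta=\zeta_j$ we obtain
\[
\iint\zeta|F-G|\Big|_0^t\le\int_0^t\!\!\iint(\cT\zeta)|F-G|+\frac1\ep\int_0^t\!\!\iint\zeta\big(C\bar\rho|F-G|+3|\mathcal R|\big).
\]
Drop the term with $\cT\zeta\le0$, let $j\to\infty$, and apply Gr\"onwall's inequality.
\end{proof}

\subsection{Entropic relaxation for the homogeneous equation}
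Since $v_\phi\le\fc$, the operator $Q$ is bounded and bilinear on $L^1(w\,dp)$. So for $0\le G_0\in L^1(w\,dp)$, the problem
\begin{equation}\label{hom}
\partial_\tau G=Q(G,G),\qquad G(0)=G_0
\end{equation}
has a unique local solution. This solution is nonnegative and conserves the five moments, so it is global. It depends continuously on $G_0$. The trend to equilibrium for \eqref{hom} is studied in \cite{SY,JSY}. We need convergence of the entropy under the physical bounds alone.

\begin{Proposition}\label{homog}
Suppose that $\int(w+|\log G_0|)G_0\,dp<\infty$ and that $G_0$ has the same five moments as a Maxwellian $M$. Then
\begin{equation}\label{Hid}
H(G(\tau)|M)+\int_0^\tau D(G)\,d\tau'=H(G_0|M),\qquad\lim_{\tau\to\infty}H(G(\tau)|M)=0 .
\end{equation}
\end{Proposition}

\begin{proof}
\emph{Step 1. The entropy identity.}
By Lemma \ref{L1}, $G$ coincides with the admissible solution given by Proposition \ref{exist} for $\ep=1$ and the $x$-independent datum $G_0$. So $\int G|\log G|\,dp$ is locally bounded in $\tau$. For $A=G'G'_*$, the inequality $\log y\le y$ with $y=Ge^{-w_*}/A$ gives
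\[
A\log^+G\le A\log^+A+A(w'+w'_*)+Ge^{-w_*}.
\]
The right side is $\lambda$-integrable, locally uniformly in $\tau$. Thus $Q^+\log^+G$ is integrable in $(\tau,p)$ on bounded time intervals. So is $Q^-|\log G|$, because $Q^-\le CG$.

For a.e.\ $p$, apply the chain rule to $(G+\delta)\log(G+\delta)$ and let $\delta\downarrow0$, using monotone convergence for $Q^+\log^-(G+\delta)$. We get
\[
G\log G\,\Big|_0^\tau=\int_0^\tau(Q^+-Q^-)(1+\log G)\,d\tau' .
\]
Every term other than $Q^+\log^-G$ is known to be integrable, so this one is too. We may therefore integrate in $p$ and use the symmetries of $\lambda$. Since $\int G\log M\,dp$ is conserved, this gives the identity in \eqref{Hid}.

In particular, the family $G(\tau)$ is uniformly integrable, and it has fixed positive mass and fixed energy. For each $L$, the measure of $\{|q|\le L:|\hat q-\hat p|\le\delta\}$ tends to zero with $\delta$, uniformly in $p$. Hence \eqref{vphi} gives
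\begin{equation}\label{freq}
\int v_\phi G_*\,dq\ge\kappa>0\qquad\text{for all }p\text{ and }\tau .
\end{equation}

\emph{Step 2. No energy escapes as $\tau\to\infty$.}
The function $Y=wG$ solves the linear equation
\[
\partial_\tau Y=\int\!\!\int v_\phi\Big(\frac{w}{w+w_*}(Y'G'_*+Y'_*G')-YG_*\Big)d\omega\,dq .
\]
Its generator is bounded on $L^1(dp)$ and on $L^1(w\,dp)$, and its flow preserves positivity. The weak form is
\[
\frac d{d\tau}\int\psi Y\,dp=\int YG_*\Big(\frac{w'\psi'+w'_*\psi'_*}{w+w_*}-\psi\Big)d\lambda .
\]
Taking $\psi=1$ shows that $\int Y\,dp$ is conserved. For a nonnegative solution in $L^1(w\,dp)$ take $\psi=w$. By \eqref{povz} and \eqref{freq},
\[
\frac d{d\tau}\int wY\,dp\le\int YG_*\Big(\frac23w_*-\frac13w\Big)d\lambda\le C\int Y\,dp-\kappa\int wY\,dp .
\]
Write $wG=Y_1+Y_2$, where $Y_1$ and $Y_2$ are the solutions with data $wG_0\one_{w\le L}$ and $wG_0\one_{w>L}$. Then $\int wY_1\,dp\le C_L$ for all $\tau$, and
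\[
\sup_{\tau\ge0}\int_{w>L'}wG\,dp\le\frac{C_L}{L'}+\int_{w>L}wG_0\,dp .
\]
So the family $wG(\tau)$ is tight.

\emph{Step 3. Strong convergence along a sequence.}
Choose $\tau_j\to\infty$ such that $G_j=G(\tau_j)$ satisfies $D(G_j)\to0$ and $y_j:=\sqrt{G_j}\rightharpoonup y$ in $L^2(dp)$. For large $L$, at least half of the mass of $G_j$ lies in $\{|p|\le L,\ G_j\le L\}$. Hence $y\ne0$. Put $e_j=y_j-y$, and let $\chi$ be as in \eqref{chi}.

By \eqref{post}, the average $\bar e_j=\frac1{4\pi}\int_{\Sp}e_j(p')\,d\omega$ depends only on $p^\alpha+q^\alpha$. It is therefore unchanged by collisions, and the symmetry of $\lambda$ gives
\[
\int\chi\,\bar e_j^{\,2}\,d\lambda=\int\chi\,\bar e_je_j'\,d\lambda=\int\chi\,\bar e_je_j\,d\lambda=\int\chi\,e_je_j'\,d\lambda\to0 .
\]
The limit holds because the last form is Hilbert--Schmidt, by \eqref{carl}. It follows that
\[
\int\chi\,e_j\,y_j'y_{j*}'\,d\lambda=\int\chi\,\bar e_j\,y_jy_{j*}\,d\lambda\to0 .
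\]
Since $\int(y_j'y_{j*}'-y_jy_{j*})^2d\lambda\le D(G_j)\to0$, we conclude that
\[
\int e_jy_j\,a_j\,dp\to0,\qquad a_j(p):=\int v_\phi\,\chi\,y_j(q)\,dq .
\]
The kernel $v_\phi\chi$ is continuous with compact support. So $a_j$ converges uniformly to $a=\int v_\phi\chi\,y(q)\,dq$. As $e_j\rightharpoonup0$, we obtain $\int ae_j^2\,dp\to0$. On any given closed ball, $a$ is continuous and positive once $L$ is large. Thus $y_j\to y$ in $L^2_{\rm loc}$, and Step 2 gives $G_j\to y^2$ in $L^1(w\,dp)$.

By Fatou's lemma $D(y^2)=0$. By Lemma \ref{inv}, $y^2$ is a Maxwellian, and it has the same moments as $M$. Then $\int(y^2-M)\log(y^2/M)\,dp=0$, so $y^2=M$.

\emph{Step 4. No entropy concentrates.}
Let $L_1=1+\sup M$ and $L_0=\frac12\inf_{|q|\le1}M$. The measures of the sets $\{G_j>L_1\}$ and $\{|q|\le1,\ G_j<L_0\}$ tend to zero. By \eqref{nu} and \eqref{carl}, for large $j$ and every $p$, the set of $(q,\omega)$ where
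\[
G_{j*}\ge L_0,\qquad G_j'\le L_1,\qquad G_{j*}'\le L_1
\]
has measure at least $\kappa$ for $v_\phi\,d\omega\,dq$. Suppose that $G_j(p)>L_2$, with $L_2$ large in terms of $L_0$ and $L_1$. Then on this set the integrand of $4D(G_j)$ is at least $\frac14L_0G_j\log G_j$. Hence
\[
\int_{G_j>L_2}G_j\log G_j\,dp\le CD(G_j)\to0 .
\]
Now
\[
0\le h(G_j|M)\le\one_{G_j>L_2}G_j\log G_j+CwG_j+M,
\]
and the right side converges in $L^1$. Along a subsequence $h(G_j|M)\to0$ a.e., so $H(G_j|M)\to0$. Since $H(G(\tau)|M)$ is nonincreasing, the proposition follows.
\end{proof}

\subsection{The hydrodynamic limit}

\begin{proof}[\textbf{Proof of Theorem \ref{thm1}}]
We treat the general case of data $\Fin^\ep$. For $x\in\Omega_0$, let $G(\tau,x,\cdot)$ solve \eqref{hom} with datum $\Fin(x,\cdot)$. Set $G=0$ for $x\notin\Omega_0$. By \eqref{match}, $\int G\,dp$ is bounded. Fix $\tau_0>0$.

Let $G^\delta$ be the mollification of $G$ in $x$ at scale $\delta$. Its density has the same bound. As $\delta\to0$, we have $G^\delta\to G$, $\partial_\tau G^\delta\to Q(G,G)$ and $Q(G^\delta,G^\delta)\to Q(G,G)$ in $C([0,\tau_0];L^1(\R^6))$. Hence
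\[
\sup_{\tau\le\tau_0}\big\|(\partial_\tau+\ep\hat p\cdot\nabla_x)G^\delta-Q(G^\delta,G^\delta)\big\|_{L^1}\le\frac{C\ep}\delta+o_\delta(1).
\]
Apply Lemma \ref{L1} to $G^\delta(t/\ep)$ for $t\le\ep\tau_0$. Letting $\ep\to0$ and then $\delta\to0$, we get
\[
\sup_{\tau\le\tau_0}\|F^\ep(\ep\tau)-G(\tau)\|_{L^1(\Omega_{\ep\tau}\times\R^3)}\to0 .
\]
So every sequence $\ep\to0$ has a subsequence along which $F^\ep(\ep\tau,x,p)\to G(\tau,x,p)$ a.e.\ for $x\in\Omega_0$. Fatou's lemma and Proposition \ref{homog} give
\begin{equation}\label{burn}
\liminf_{\ep\to0}\frac1\ep\int_0^{\ep\tau_0}\cD^\ep\,dt\ge\int_{\Omega_0}\int_0^{\tau_0}D(G)\,d\tau\,dx=\lim_{\ep\to0}\cH^\ep(0)-\beta(\tau_0),
\end{equation}
where
\[
\beta(\tau_0)=\int_{\Omega_0}H\big(G(\tau_0,x)\,|\,M(0,x)\big)\,dx .
\]
By Proposition \ref{homog} and dominated convergence, $\beta(\tau_0)\to0$ as $\tau_0\to\infty$.

We return to \eqref{key}. The Gr\"onwall argument after it shows that $\cE^\ep\le C$ and $\int_0^T\cD^\ep\le C\ep$. So the last term of \eqref{key} is $O(\sqrt\ep)$, and $\int_0^{\ep\tau_0}\cE^\ep\to0$. We keep the full dissipation on the left of \eqref{key} and use \eqref{burn}. For a.e.\ $t\in(\ep\tau_0,T)$,
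\[
\cE^\ep(t)\le\beta(\tau_0)+o(1)+C\int_{\ep\tau_0}^t\cE^\ep\,dt',
\]
where $o(1)$ does not depend on $t$. Gr\"onwall's inequality and the lower semicontinuity of $\cH^\ep$ give
\[
\limsup_{\ep\to0}\ \sup_{\ep\tau_0<t\le T}\cH^\ep(t)\le e^{CT}\beta(\tau_0).
\]
Since $t_\ep>\ep\tau_0$ for small $\ep$, we may let $\tau_0\to\infty$. Together with \eqref{cl3}, this proves \eqref{conv}.
\end{proof}

\section{The optimal convergence rate and the Newtonian limit}\label{sec6}

In this section $|\nabla U|\le\Lambda$ and $|\nabla^2U|\le\Lambda$. Constants may depend on $K$ and $\Lambda$, but not on $\fc$ or $\ep$.

\begin{Lemma}\label{phi}
The function $\phi$ in \eqref{CE} is Lipschitz in $(t,x)$, and $|\phi|+|\nabla\phi|\lesssim w^2$.
\end{Lemma}

\begin{proof}
Since $\Psi=\Psi-\bP\Psi$, the function $\phi$ is a linear combination, with coefficients $\partial_iU_j$, of the functions
\[
\phi_U=-\bL_U^{-1}(\mathbf I-\bP_U)\big(\hat p_i\,\partial_{U_j}\log M_U\big).
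\]
Here $\partial_0=\partial_t$ and $\hat p_0=1$. Proposition \ref{gap} gives $|\phi_U|\lesssim w^2$. For $U,V\in K$ we have $|M_U-M_V|\lesssim|U-V|e^{-\eta w}$. Therefore
\begin{gather*}
|\bL_U(\phi_U-\phi_V)|\le|\bL_U\phi_U-\bL_V\phi_V|+|(\bL_V-\bL_U)\phi_V|\lesssim|U-V|\,\nu w^2,\\
|\bP_U(\phi_U-\phi_V)|=|(\bP_V-\bP_U)\phi_V|\lesssim|U-V|\,w .
\end{gather*}
A second use of Proposition \ref{gap} gives $|\phi_U-\phi_V|\lesssim|U-V|w^2$, and the lemma follows.
\end{proof}

We keep the notation \eqref{fxi} and define
\[
\varphi=\frac\ep2\phi,\qquad\phi_\ep=\phi\,\one_{w\le\ep^{-1/4}},\qquad b(z)=\frac{z-1}{z+1}.
\]
We write $\dot b=2/(1+z)^2$ for the derivative of $b$. Then
\begin{equation}\label{cut}
|\phi_\ep|\lesssim\ep^{-1/2},\qquad\|\phi-\phi_\ep\|_\nu\lesssim\ep,\qquad|\Delta\phi|\lesssim w^2w_*^2 .
\end{equation}
Elementary calculus gives
\begin{equation}\label{b}
|b|\le\min\{1,2|f|\},\qquad2z\dot b=1-b^2,\qquad|2\dot b\sqrt{zz_*}-1|\lesssim\min\{1,|f|\}+|f_*| .
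\end{equation}
We introduce a corrector $\pi_\ep$ and a modified entropy density $\tilde h$:
\[
\pi_\ep=-2\ep M\phi_\ep b(z)+8\ep^2M\phi^2,\qquad\tilde h=h+\pi_\ep .
\]
Since $2\ep|\phi_\ep b|\le\frac12f^2+8\ep^2\phi^2$ and $Mf^2\le h$, we have the pointwise bounds
\begin{equation}\label{equiv}
\tfrac12h\le\tilde h\le\tfrac32h+16\ep^2M\phi^2 .
\end{equation}
By (A1), $\cT z=Q(F,F)/(\ep M)-z\Psi$ along almost every characteristic. Hence
\begin{equation}\label{Tpi}
\cT\pi_\ep=-2\phi_\ep\dot b\,Q(F,F)+2\ep M\phi_\ep\Psi z\dot b-2\ep b\,\cT(M\phi_\ep)+8\ep^2\cT(M\phi^2).
\end{equation}

\begin{Lemma}\label{square}
The function $\cT\pi_\ep$ is integrable on $\cC\times\R^3$. There is $\ep_0=\ep_0(K,\Lambda)>0$ such that, for $\ep\le\ep_0$ and a.e.\ $(t,x)\in\cC$,
\[
-\frac1\ep D(F)-\int\Psi(F-M)\,dp+\int\cT\pi_\ep\,dp\le-\frac{D_\varphi}{2\ep}+C(\fc H+\ep^2).
\]
\end{Lemma}

\begin{proof}
Write $A\approx B$ if
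\begin{equation}\label{err}
|A-B|\lesssim\fc H+\ep^2+\ep^{-1/2}D_\varphi+H^{1/4}\sqrt{D_\varphi}.
\end{equation}
The terms $\ep\sqrt H$, $\ep\sqrt{D_\varphi}$ and $\sqrt{\fc HD_\varphi}$ are all bounded by the right side of \eqref{err}.

\emph{Step 1. The flux.} Since $\Psi=-\bL\phi$ and $\Delta f=\xi-f'f'_*+ff_*$,
\begin{align*}
-\int\Psi(F-M)\,dp&=\frac12\int\Delta\phi\,\Delta f\,d\lambda_M-\int\Psi f^2M\,dp\\
&=\frac12\int\xi\,\Delta\phi\,d\lambda_M+\int\Delta\phi\,ff_*\,d\lambda_M-\int\Psi f^2M\,dp .
\end{align*}
By \eqref{cut}, the second integral is bounded by $C(\int\nu w^2|f|M\,dp)^2\lesssim H$. The third is estimated by \eqref{cl2} with $a=C\ep$. Thus
\begin{equation}\label{s1}
-\int\Psi(F-M)\,dp\approx\frac12\int\xi\,\Delta\phi\,d\lambda_M .
\end{equation}

\emph{Step 2. The collision term in \eqref{Tpi}.} We have $z'z'_*-zz_*=2\sqrt{zz_*}\,\xi+\xi^2$. By symmetry, $\int\phi\,\xi\,d\lambda_M=-\frac14\int\xi\,\Delta\phi\,d\lambda_M$. Therefore
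\[
-2\int\phi_\ep\dot b\,Q(F,F)\,dp=\frac12\int\xi\,\Delta\phi\,d\lambda_M-2\int\Xi\,\xi\,d\lambda_M-2\int\phi_\ep\dot b\,\xi^2\,d\lambda_M,
\]
where $\Xi=\phi_\ep(2\dot b\sqrt{zz_*}-1)+\phi_\ep-\phi$. By \eqref{vphi}, \eqref{cut} and \eqref{b},
\begin{gather*}
\|\Xi\|_\lambda^2\lesssim\int\nu w^4|f|M\,dp+\|f\|_\nu^2+\ep^2\lesssim\sqrt H+\fc H+\ep^2,\\
\int|\Xi\,\Delta\varphi|\,d\lambda_M\lesssim\ep(\sqrt H+\ep).
\end{gather*}
Writing $\xi=(\xi-\Delta\varphi)+\Delta\varphi$, we obtain $\int|\Xi\,\xi|\,d\lambda_M\approx0$. In the same way,
\[
\int|\phi_\ep|\dot b\,\xi^2\,d\lambda_M\lesssim\ep^{-1/2}D_\varphi+\ep^2 .
\]
Thus
\begin{equation}\label{s2}
-2\int\phi_\ep\dot b\,Q(F,F)\,dp\approx\frac12\int\xi\,\Delta\phi\,d\lambda_M .
\end{equation}
Since $D_\varphi\lesssim D(F)+\ep^2$, the same bounds show that $\int|\phi_\ep\dot b\,Q(F,F)|\,dp$ is at most $C_\ep(1+\fc H+D(F))$. This is integrable on $\cC$.

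\emph{Step 3. The remaining terms.} By Lemma \ref{phi}, the other terms of \eqref{Tpi} are bounded by $Cw^4M$. So $\cT\pi_\ep$ is integrable. By \eqref{b} and \eqref{cut},
\begin{equation}\label{s3}
2\ep\int M\phi_\ep\Psi z\dot b\,dp=\ep\langle\phi,\Psi\rangle+O(\ep\sqrt H+\ep^2)\approx-\frac\ep4\|\Delta\phi\|_\lambda^2 .
\end{equation}
The integrals in $p$ of the last two terms of \eqref{Tpi} are $O(\ep\sqrt H)$ and $O(\ep^2)$.

Now add \eqref{s1}--\eqref{s3} and use $D(F)\ge\|\xi\|_\lambda^2$. The leading terms are
\[
-\frac1\ep\|\xi\|_\lambda^2+\int\xi\,\Delta\phi\,d\lambda_M-\frac\ep4\|\Delta\phi\|_\lambda^2=-\frac1\ep D_\varphi .
\]
For the errors in \eqref{err}, we have $C\ep^{-1/2}\le1/(4\ep)$ when $\ep$ is small. Finally,
\[
CH^{1/4}\sqrt{D_\varphi}\le\frac{D_\varphi}{4\ep}+C^2\ep\sqrt H\le\frac{D_\varphi}{4\ep}+C^2(H+\ep^2).
\]
This proves the lemma.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm2}(ii) and (iii)}]
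Since $\cT\pi_\ep$ is integrable, integration along characteristics gives, for $\zeta=\zeta_j$,
\[
\iint\zeta\pi_\ep(t)=\iint\zeta\pi_\ep(0)+\int_0^t\!\!\iint\big((\cT\zeta)\pi_\ep+\zeta\,\cT\pi_\ep\big).
\]
Add this to \eqref{rei}. The terms containing $\cT\zeta$ combine into $(\cT\zeta)\tilde h$, which is nonpositive by \eqref{equiv}. Apply Lemma \ref{square} and \eqref{equiv}, and let $j\to\infty$. For a.e.\ $t$,
\[
\cE(t)+\frac1\ep\int_0^t\!\!\int_{\Omega_{t'}}D_\varphi\,dx\,dt'\le3\cH(0)+C(1+T)\ep^2R^3+C\fc\int_0^t\cE\,dt' .
\]
Gr\"onwall's inequality and lower semicontinuity give
\begin{equation}\label{final}
\sup_{0\le t\le T}\cH(t)+\frac1\ep\int_\cC D_\varphi\,dx\,dt\le Ce^{C\fc T}\big(\cH(0)+\ep^2R^3\big).
\end{equation}
This proves \eqref{est2}.

Next, $z=1+2f+f^2$ and $f-\bP f=\varphi+r$. Hence
\[
F^\perp-\ep M\phi=M\big(2r+f^2-\bP(f^2)\big).
\]
By \eqref{P}, \eqref{cl1} and \eqref{cl2},
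\[
\int w|F^\perp-\ep M\phi|\,dp\lesssim\fc H+\ep^2+\sqrt{D_\varphi}.
\]
Integrating over $\cC$ and using \eqref{final} gives \eqref{est3}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm3}}]
Apply \eqref{est2} to $U^\fc$ with $R=R_0+\fc T$, so that $B_{R_0}\subset\Omega_t$ for $t\le T$. The factor $R^3$ is absorbed by the exponential. By \eqref{cl3},
\[
\sup_{0\le t\le T}\|F^{\ep,\fc}(t)-M_{U^\fc(t)}\|_{L^1(B_{R_0}\times\R^3)}\le Ce^{C\fc}\big(\ep+\sqrt{\cH(0)}\big).
\]
Next, $0\le1+\frac12|p|^2-w\le|p|^4/(8\fc^2)$. It follows that $Z(\theta)=(2\pi\theta)^{3/2}+O(\fc^{-2})$. By \eqref{logM} and \eqref{family},
\[
|\log M_{U^\fc}-\log\mu_{U^\infty}|\le C\fc^{-2}(1+|p|)^4 .
\]
Both Maxwellians are bounded by $Ce^{-2\eta|p|}$. So $\int|M_{U^\fc}-\mu_{U^\infty}|\,dp\le C\fc^{-2}$, and \eqref{est4} follows.
\end{proof}

\section{Appendix: Existence of admissible solutions}

We prove Proposition \ref{exist} with $\ep$ and $\fc$ fixed. We use the scheme of DiPerna--Lions \cite{DL}. It was adapted to \eqref{rb} in \cite{DE}, and in \cite[Theorem 1.1 and Section 3]{Jiang} for a class of kernels that includes hard balls.

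In this scheme $v_\phi$ is replaced by $v_\phi\varsigma_j$, where $0\le\varsigma_j\uparrow1$ are cutoffs that respect the collision symmetries. The collision operator is also divided by $1+\rho^j/j$, where $\rho^j=\int F^j\,dp$. Let $D_j$ be the corresponding dissipation. We choose smooth compactly supported data $\Fin^j\ge0$ such that $w\Fin^j\to w\Fin$ and $\Fin^j\log\Fin^j\to\Fin\log\Fin$ in $L^1(B_R\times\R^3)$ for every $R$. We take two facts from the cited works.

(a) Each approximate problem has a unique global nonnegative solution $F^j$. It is bounded and has finite energy on bounded time intervals. In a backward light cone it depends only on the data at the base.

(b) If the mass, energy, entropy and entropy dissipation are bounded uniformly in $j$, then a subsequence converges weakly in $L^1$ on bounded time intervals. The averages $\int F^ja\,dp$, with $a\in L^\infty(\R^3)$, converge strongly in $L^1$. The limit $F$ is continuous in time with values in $L^1$ and satisfies (A1).

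By (a), fact (b) also applies locally in $x$: one cuts off the data outside large balls and extracts a diagonal subsequence.

\emph{Step 1. Uniform bounds.} The gain and loss terms of the approximate equation are integrable against $w$. So $F^j$ satisfies (A2) with $m=0$. Since $F^j$ is bounded, its entropy is locally finite. The chain rule computation in Step 1 of the proof of Proposition \ref{homog} then applies along characteristics. It gives (A3), with $D_j$ in place of $D$.

Taking $\psi=\zeta w$ in (A2) bounds the local energy. Adding (A3) to (A2) with $\psi=\zeta(w-1)$, and using $h\ge0$ and $\cT\zeta\le0$, gives
\[
\iint\zeta\,h(F^j|e^{-w})(t)+\frac1\ep\int_0^t\!\!\int\zeta D_j(F^j)\le\iint\zeta(0)\,h(\Fin^j|e^{-w}).
\]
Hence (b) applies, and the limit $F$ has the bounds required in Definition \ref{def}.

\emph{Step 2. Proof of \emph{(A2)}.} Compactify $\R^3_p$ by adding a sphere at infinity. Along a subsequence, the measures $wF^j\,dp\,dx\,dt$ converge weakly, locally in $(t,x)$. The limit is $wF\,dp\,dx\,dt$ plus a nonnegative measure carried by that sphere. The local energy is bounded uniformly in time, so this measure has the form $m_t\,dt$. For $\psi$ as in (A2), both $\psi/w$ and $(\cT\psi)/w$ extend continuously to the sphere at infinity. We multiply the identity for $F^j$ by a test function of $t$, integrate, and pass to the limit. This gives (A2).

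\emph{Step 3. Proof of \emph{(A3)}.} Integrate the inequality for $F^j$ against a nonnegative test function of $t$, and move the term with $\cT\zeta$ to the left. The convex function $F\log F$ then has the nonnegative bounded weights $\zeta$ and $-\cT\zeta$. Its negative part is at most $\sqrt wF+Ce^{-\sqrt w/2}$, which has uniformly small tails. So both entropy terms are weakly lower semicontinuous along the sequence.

For the dissipation we argue as in \cite{DL2}. Fix $\delta>0$ and put $A_j=F^jF^j_*/(1+\delta\rho^j)$. Replacing $F^j$ by $\min\{F^j,L\}\one_{|p|\le L}$ in the numerator changes $A_j$ by an amount that is small in $L^1$ for large $L$, uniformly in $j$ and locally in $(t,x)$. So the sequence $A_j$ is weakly compact. Testing against product functions and using the strong convergence of averages, we find
\[
A_j\rightharpoonup A:=\frac{FF_*}{1+\delta\rho},\qquad\rho=\int F\,dp .
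\]
By the symmetry of $\lambda$, also $A_j'\rightharpoonup A'$. For $j\ge\max\{i,1/\delta\}$,
\[
D_j(F^j)\ge\frac14\int\varsigma_i\,(A_j'-A_j)\log\frac{A_j'}{A_j}\,d\lambda .
\]
The integrand is a nonnegative, convex, lower semicontinuous function of $(A_j,A_j')$. We let $j\to\infty$, then $i\to\infty$ and $\delta\to0$. This gives (A3) and completes the proof of Proposition \ref{exist}.

\begin{thebibliography}{99}

\bibitem{Alves} N. J. Alves, From nonisothermal BGK to Euler Maxwellians via relative entropy, arXiv:2603.25487.

\bibitem{And} H. Andr\'easson, Regularity of the gain term and strong $L^1$ convergence to equilibrium for the relativistic Boltzmann equation, SIAM J. Math. Anal. 27 (1996).

\bibitem{BGL} C. Bardos, F. Golse and C. D. Levermore, Fluid dynamic limits of kinetic equations II, Comm. Pure Appl. Math. 46 (1993).

\bibitem{BV} F. Berthelin and A. Vasseur, From kinetic equations to multidimensional isentropic gas dynamics before shocks, SIAM J. Math. Anal. 36 (2005).

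\bibitem{BGP} F. Bouchut, F. Golse and M. Pulvirenti, Kinetic Equations and Asymptotic Theory, Gauthier-Villars, 2000.

\bibitem{Caflisch} R. E. Caflisch, The fluid dynamic limit of the nonlinear Boltzmann equation, Comm. Pure Appl. Math. 33 (1980).

\bibitem{CIP} C. Cercignani, R. Illner and M. Pulvirenti, The Mathematical Theory of Dilute Gases, Springer, 1994.

\bibitem{CK} C. Cercignani and G. M. Kremer, On relativistic collisional invariants, J. Stat. Phys. 96 (1999).

\bibitem{CKK} M. Choe, M.-J. Kang and C. Kim, Hydrodynamic limit of the Boltzmann equation toward generic Riemann solutions with shocks, arXiv:2605.24392.

\bibitem{Daf} C. M. Dafermos, The second law of thermodynamics and stability, Arch. Ration. Mech. Anal. 70 (1979).

\bibitem{DL} R. J. DiPerna and P.-L. Lions, On the Cauchy problem for Boltzmann equations: global existence and weak stability, Ann. of Math. 130 (1989).

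\bibitem{DL2} R. J. DiPerna and P.-L. Lions, Global solutions of Boltzmann's equation and the entropy inequality, Arch. Ration. Mech. Anal. 114 (1991).

\bibitem{DE} M. Dudy\'nski and M. L. Ekiel-Je\.zewska, Global existence proof for relativistic Boltzmann equation, J. Stat. Phys. 66 (1992).

\bibitem{GS} R. T. Glassey and W. A. Strauss, Asymptotic stability of the relativistic Maxwellian, Publ. Res. Inst. Math. Sci. 29 (1993).

\bibitem{GSR} F. Golse and L. Saint-Raymond, The incompressible Navier--Stokes limit of the Boltzmann equation for hard cutoff potentials, J. Math. Pures Appl. 91 (2009).

\bibitem{Groot} S. R. de Groot, W. A. van Leeuwen and Ch. G. van Weert, Relativistic Kinetic Theory, North-Holland, 1980.

\bibitem{GMM} M. P. Gualdani, S. Mischler and C. Mouhot, Factorization of non-symmetric operators and exponential $H$-theorem, M\'em. Soc. Math. Fr. 153 (2017).

\bibitem{GJJ} Y. Guo, J. Jang and N. Jiang, Local Hilbert expansion for the Boltzmann equation, Kinet. Relat. Models 2 (2009).

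\bibitem{GX} Y. Guo and Q. Xiao, Global Hilbert expansion for the relativistic Vlasov--Maxwell--Boltzmann system, Comm. Math. Phys. 384 (2021).

\bibitem{HWWY} F. Huang, Y. Wang, Y. Wang and T. Yang, The limit of the Boltzmann equation to the Euler equations for Riemann problems, SIAM J. Math. Anal. 45 (2013).

\bibitem{JSY} J. W. Jang, R. M. Strain and S.-B. Yun, Propagation of uniform upper bounds for the spatially homogeneous relativistic Boltzmann equation, arXiv:1907.05784.

\bibitem{JLM} N. Jiang, C. D. Levermore and N. Masmoudi, Remarks on the acoustic limit for the Boltzmann equation, Comm. Partial Differential Equations 35 (2010).

\bibitem{Jiang} Z. Jiang, Global existence proof for relativistic Boltzmann equation with hard interactions, J. Stat. Phys. 130 (2008); arXiv:0901.0372.

\bibitem{Lach} M. Lachowicz, On the initial layer and the existence theorem for the nonlinear Boltzmann equation, Math. Methods Appl. Sci. 9 (1987).

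\bibitem{LR} H. Lee and A. D. Rendall, The spatially homogeneous relativistic Boltzmann equation with a hard potential, arXiv:1301.0106.

\bibitem{LZ} Y. Li and M. Zhong, Incompressible Navier--Stokes limit of the relativistic Boltzmann equation with the optimal convergence rate, arXiv:2609.22738.

\bibitem{Lions} P.-L. Lions, Compactness in Boltzmann's equation via Fourier integral operators and applications I, II, J. Math. Kyoto Univ. 34 (1994).

\bibitem{LM} P.-L. Lions and N. Masmoudi, From the Boltzmann equations to the equations of incompressible fluid mechanics I, II, Arch. Ration. Mech. Anal. 158 (2001).

\bibitem{Nishida} T. Nishida, Fluid dynamical limit of the nonlinear Boltzmann equation to the level of the compressible Euler equation, Comm. Math. Phys. 61 (1978).

\bibitem{OVY} S. Olla, S. R. S. Varadhan and H.-T. Yau, Hydrodynamical limit for a Hamiltonian system with weak noise, Comm. Math. Phys. 155 (1993).

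\bibitem{SR1} L. Saint-Raymond, Convergence of solutions to the Boltzmann equation in the incompressible Euler limit, Arch. Ration. Mech. Anal. 166 (2003).

\bibitem{SR2} L. Saint-Raymond, Hydrodynamic limits: some improvements of the relative entropy method, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).

\bibitem{SR3} L. Saint-Raymond, Hydrodynamic Limits of the Boltzmann Equation, Lecture Notes in Math. 1971, Springer, 2009.

\bibitem{SS} J. Speck and R. M. Strain, Hilbert expansion from the Boltzmann equation to relativistic fluids, Comm. Math. Phys. 304 (2011).

\bibitem{Strain} R. M. Strain, Coordinates in the relativistic Boltzmann theory, Kinet. Relat. Models 4 (2011).

\bibitem{SY} R. M. Strain and S.-B. Yun, Spatially homogeneous Boltzmann equation for relativistic particles, SIAM J. Math. Anal. 46 (2014).

\bibitem{UA} S. Ukai and K. Asano, The Euler limit and initial layer of the nonlinear Boltzmann equation, Hokkaido Math. J. 12 (1983).

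\bibitem{WX} Y. Wang and C. Xiao, Hydrodynamic limit and Newtonian limit from the relativistic Boltzmann equation to the classical Euler equations, arXiv:2308.16646.

\bibitem{WXZ} Y. Wang, H. Xiong and H. Zhang, Hydrodynamic limit and Newtonian limit from the relativistic Vlasov--Maxwell--Boltzmann system to the classical Euler--Poisson system, arXiv:2605.16382.

\bibitem{Yau} H.-T. Yau, Relative entropy and hydrodynamics of Ginzburg--Landau models, Lett. Math. Phys. 22 (1991).

\bibitem{Yu} S.-H. Yu, Hydrodynamic limits with shock waves of the Boltzmann equation, Comm. Pure Appl. Math. 58 (2005).

\end{thebibliography}

\end{document}
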